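\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\go}[1]{\xrightarrow{#1}}
\newcommand{\back}[1]{\xrightarrow{\overline{#1}}}

\title{A simply connected symplectic $4$-manifold\\ with $\chi=2$ and $c_1^2=17$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a minimal symplectic $4$-manifold which is homeomorphic, but not diffeomorphic, to $3\CP\#2\CPb$. Its Euler number, $7$, is the least possible for a simply connected symplectic $4$-manifold of positive signature lying strictly below the Bogomolov--Miyaoka--Yau line. It follows that $3\CP\#2\CPb$ carries infinitely many irreducible smooth structures.
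\end{abstract}

{\let\thefootnote\relax
\footnotetext{\emph{2020 Mathematics Subject Classification}: 57K43, 57R55, 14N20.}
\footnotetext{\emph{Keywords}: symplectic geography, exotic $4$-manifolds, positive signature, line arrangements.}}

\setcounter{section}{-1}
\section{Introduction}

The geography problem asks which pairs
\[
\chi=\tfrac14(e+\sigma),\qquad c_1^2=2e+3\sigma
\]
are realized by closed, simply connected, minimal symplectic $4$-manifolds. It is conjectured that these manifolds satisfy the Bogomolov--Miyaoka--Yau inequality $c_1^2\le 9\chi$, and the only known one attaining equality is $\CP$.

In negative signature, that is for $0\le c_1^2<8\chi$, the problem was solved in \cite{ABBKP,AP}. In signature zero, small examples were given in \cite{BH,Ba}, and Kronheimer has recently constructed a symplectic exotic $S^2\times S^2$; see \cite{Pen,Bra} and the references there, also for $\CP\#\CPb$.

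In positive signature the known exotic examples are much larger. The smallest we are aware of are those of Akhmedov, Sakall{\i} and Yeung \cite{ASY}, which are built from ball quotients and begin with $17\CP\#16\CPb$; for related constructions see \cite{AY,APSY}. The first lattice point with $8\chi<c_1^2<9\chi$, on the other hand, is $(\chi,c_1^2)=(2,17)$. So the first case of the problem in this region is the following.

\smallskip
\emph{Is there a minimal symplectic $4$-manifold homeomorphic to $3\CP\#2\CPb$?}
\smallskip

We show that the answer is yes. The statement below collects Proposition \ref{prop:symplectic}, Theorem \ref{thm:homeo}, Theorem \ref{thm:minimal} and Corollary \ref{cor:infinite}.

\begin{main}
There exists a closed, simply connected, minimal symplectic $4$-manifold $M$ with
\[
e(M)=7,\qquad \sigma(M)=1,\qquad \chi(M)=2,\qquad c_1^2(M)=17.
\]
It is homeomorphic but not diffeomorphic to $3\CP\#2\CPb$. Moreover, this homeomorphism class contains infinitely many pairwise non-diffeomorphic minimal symplectic $4$-manifolds.
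\end{main}

Let us point out three features of this result.
\begin{itemize}
\item The Euler number cannot be lowered without reaching the Bogomolov--Miyaoka--Yau line. Indeed, a simply connected symplectic $4$-manifold with $\sigma>0$ and $e<7$ has $(b^+,b^-)=(1,0)$, $(3,0)$ or $(3,1)$, hence $c_1^2\ge 9\chi$.
\item Reversing the orientation, we get infinitely many irreducible smooth structures on $2\CP\#3\CPb$.
\item The construction uses neither ball quotients nor machine computation.
\end{itemize}

The manifold $M$ is assembled from two open surfaces: the product of two thrice-punctured spheres, and the complement of eight lines in $\PP^2$. Their logarithmic Chern numbers $(c_2,c_1^2)$ are $(1,2)$ and $(6,15)$. We glue the parts of their boundaries in pairs, by a variant of the symplectic sum \cite{Go} and of the $3$-fold and $4$-fold sums of Symington and McDuff \cite{Sy,MS}. Such multifold sums were applied to small $4$-manifolds by Fintushel and Stern \cite{FS11}, and gluing the components of a divisor to one another is the usual way of building stable surfaces, see \cite{FPR}.

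Two further ingredients make the construction work. First, a suitable self-gluing of the product forces its fundamental group, a product of two free groups, to have nilpotent image. Second, we allow the pieces to wind three times around one torus. The symplectic form does not extend across this torus, but a perturbation of it does.

Section \ref{sec:blocks} describes the cut-and-paste operations. In Section \ref{sec:construction} we use them to build an open symplectic manifold $M^\circ$ with one end. Section \ref{sec:group} is the heart of the paper: we prove there that $\pi_1(M^\circ)$ is finite cyclic, generated by a loop around the end. In Section \ref{sec:closed} we close up the end and finish the proof of the Main Theorem.

\bigskip
\noindent\textbf{Notation and conventions.} We write $e$ for the Euler number, $\sigma$ for the signature and $K$ for the canonical class. A $4$-manifold is \emph{minimal} if it contains no smoothly embedded sphere of square $-1$. Angles take values in $\RR/\ZZ$. Paths are composed from left to right, and $H'$ is the commutator subgroup of a group $H$.

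\section{Symplectic manifolds with toric corners}\label{sec:blocks}

\subsection{Corners and blocks}

A \emph{quadrant} is the manifold
\[
\{(x,\theta,\rho,\varphi)\;:\;x,\rho\ge0,\ 0<x+\rho<\delta\},\qquad \omega=dx\wedge d\theta+d\rho\wedge d\varphi,
\]
where $\theta,\varphi$ are angles. Only its germ at the missing torus $x=\rho=0$ will matter. It has two \emph{sides}. On the side $\{\rho=0\}$ we call the $\varphi$-circle the \emph{meridian} $\mu$, and the $\theta$-circle the \emph{longitude} $\lambda$. For the other side we interchange $(x,\theta)$ and $(\rho,\varphi)$.

Two sides $\{\rho=0\}$ and $\{\rho'=0\}$ can be glued with \emph{twist} $n\in\ZZ$, by means of the symplectic change of coordinates
\begin{equation}\label{eq:twist}
x'=x-n\rho,\qquad \theta'=\theta,\qquad \rho'=-\rho,\qquad \varphi'=-\varphi-n\theta .
\end{equation}
This rule is symmetric in the two sides, and it acts on loops by
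\begin{equation}\label{eq:loops}
\mu\longmapsto \mu'^{-1},\qquad \lambda\longmapsto\lambda'\mu'^{-n}.
\end{equation}
A \emph{corner} is a chain or a cycle of quadrants glued in this way; in the second case it is \emph{closed}. Two quadrants glued with twist $0$ form a \emph{straight} corner. This is the product of $T^2$ and a half-plane, with the torus over the origin removed.

Given a closed corner with successive twists $n_1,\dots,n_k$, put
\begin{equation}\label{eq:fan}
v_0=(1,0),\qquad v_1=(0,1),\qquad v_{i+1}=-n_iv_i-v_{i-1}.
\end{equation}
By \eqref{eq:twist}, the coordinates $(x,\rho)$ of the successive quadrants develop onto the cones spanned by $v_{i-1},v_i$, and the angles transform dually. We say that the corner has \emph{trivial monodromy} if $v_k=v_0$ and $v_{k+1}=v_1$. It is then diffeomorphic to $T^2\times(D^2\setminus 0)$, with
\begin{equation}\label{eq:end}
\omega=d(p_1\,d\theta_1+p_2\,d\theta_2),
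\end{equation}
where $(p_1,p_2)$ maps $D^2\setminus0$ onto a punctured neighbourhood of $0\in\RR^2$ as a finite covering. If this covering has degree one, the corner is \emph{regular}. The sequences $(1,1,1)$ and $(n,0,-n,0)$ give regular corners, since for them \eqref{eq:fan} is the fan of $\PP^2$ and of a Hirzebruch surface.

\begin{definition}
A \emph{block} is a symplectic $4$-manifold with boundary which is the union of a compact set and finitely many disjoint corners, and has the following property. Every boundary component $F$, called a \emph{face}, is a principal circle bundle over a non-compact surface $S$, the form $\omega|_F$ is the pull-back of an area form on $S$, and the circle acts by rotating $\varphi$ on each side contained in $F$.
\end{definition}

The sides contained in $F$ are its \emph{ends}. The \emph{area} of $F$ is that of $S$. Its \emph{weight} is the integer $w$ such that the sum of the longitudes of its ends equals $w\mu$ in $H_1(F;\ZZ)$.

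We use the coisotropic neighbourhood theorem \cite{Got} in the following form. For any connection form $\vartheta$ on $F$, there is a collar of $F$ on which $\omega=\omega_S+d(\rho\vartheta)$ with $\rho\ge0$. If such a collar is given near the ends, it can be kept unchanged close to them.

\subsection{Four operations}

\noindent\textbf{Filling.} To a regular closed corner we add the torus $T^2\times0$. The form \eqref{eq:end} extends symplectically, and the new torus is Lagrangian.

\smallskip
\noindent\textbf{Welding.} To a straight corner we add the missing torus, which becomes part of the boundary. Two ends of the base surfaces are thereby joined along a circle, the \emph{seam}.

\smallskip
\noindent\textbf{Cutting.} This is the inverse of welding. Let $\lambda$ be a lift to a face of a simple closed curve in its base. By the collar theorem, removing the torus over this curve produces a straight corner. We can choose the coordinates so that the two new ends have longitudes $\lambda$ and $\lambda^{-1}$.

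\smallskip
Welding and cutting do not change the interior of the block. They preserve the total area and the total weight of the faces involved. The last operation is \textbf{gluing}.

\begin{lemma}\label{lem:gluing}
Let $F\to S$ and $F'\to S'$ be distinct faces of a block, with the same area and with weights $w,w'$. Let $f\colon S\to S'$ be an orientation-preserving diffeomorphism, and assign to each end of $F$ an integer $n_i$, so that
\begin{equation}\label{eq:sum}
\textstyle\sum n_i=w+w'.
\end{equation}
Then $F$ can be glued to $F'$ by a bundle map covering a diffeomorphism isotopic to $f$, with twist $n_i$ at the $i$-th end, and the result is a block.
\end{lemma}

\begin{proof}
After an isotopy, $f$ is the identity in the coordinates $(x,\theta)$ near the ends. As the areas agree, Moser's argument makes it area-preserving as well. The bundles are trivial, so $f$ lifts to a map reversing the circle action. By \eqref{eq:loops} and the definition of the weights, the twists of any such lift add up to $w+w'$. Multiplying the lift by a map $S\to S^1$, we can change the twists by arbitrary integers with sum zero. So we can arrange that near each end the lift is the restriction of \eqref{eq:twist} with $n=n_i$.

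Choose a connection on $F$ equal to $d\varphi$ near the ends, and carry its negative over to $F'$. Near the ends, \eqref{eq:twist} provides collars for these two connections. Extend them over $F$ and $F'$. The two collars fit together to a symplectic neighbourhood of the glued face.
\end{proof}

\subsection{The block of a log surface}\label{subsec:log}

Let $V$ be a smooth projective surface, and let $D$ be a simple normal crossing divisor with rational components such that $K_V+D$ is ample. Take a K\"ahler form $\omega$ in the class $c_1(K_V+D)$.

We may assume that near each node $\omega$ is standard, in holomorphic coordinates in which $D=\{z_1z_2=0\}$. To achieve this, take a local potential with a non-degenerate minimum, of value $0$, at the node. Replace it by its regularized maximum with $\delta|z|^2+\delta'$, where $0<\delta'\ll\delta\ll1$, and rescale the coordinates.

By the symplectic neighbourhood theorem, each component $C$ of $D$ has a tubular neighbourhood with a Hamiltonian circle action rotating the normal discs, standard near the nodes. Replace each normal disc by the cylinder $\{(\rho,\varphi):0\le\rho<\delta\}$, where $\rho$ is the moment map, and delete the tori over the nodes. This gives a block with interior $V\setminus D$.

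It has a quadrant for each node, and a face for each component $C$, which we also denote by $C$. We name an end of $C$ after the other component through the node; the longitude of the end is the meridian of that component. If $C$ contains $k$ nodes, then
\begin{equation}\label{eq:area}
\operatorname{area}(C)=(K_V+D)\cdot C=k-2,\qquad \operatorname{weight}(C)=-C^2 .
\end{equation}

\section{The open manifold $M^\circ$: construction}\label{sec:construction}

\subsection{The two log surfaces}

Let $V_1=\PP^1\times\PP^1$, and let $D_1$ consist of the fibres $A_1,A_2,A_3$ and $B_1,B_2,B_3$ of the two projections over $0,1,\infty$. The class $K_{V_1}+D_1$ is ample of square $2$, and $U_1=V_1\setminus D_1$ has Euler number $1$. All six faces have weight $0$.

Next consider the eight lines of $\PP^2$ with affine equations
\[
X_0:x=0,\qquad X_\pm:x=\pm1,\qquad Y_0:y=0,\qquad Y_\pm:y=\pm1,\qquad L_\pm:y=\pm x .
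\]
This is the deleted $B_3$ arrangement of \cite{Su}. It has a quadruple point at the origin, six triple points and four double points. Let $V_2$ be the blow-up of the first seven of these points. We denote the exceptional curves by $E_0$ over the origin, by $E_1,E_2,E_3,E_4$ over $(1,1)$, $(-1,1)$, $(-1,-1)$, $(1,-1)$, and by $E_X,E_Y$ over the points at infinity of $X_0,Y_0$. Let $D_2$ be the reduced total transform of the lines. Its components and its $26$ nodes are displayed in Table \ref{tab:faces}.

\begin{table}[h]
\centering
\begin{tabular}{c|c|l||c|c|l}
face & weight & ends & face & weight & ends\\ \hline
$X_0$ & $1$ & $E_0,E_X,Y_+,Y_-$ & $E_0$ & $1$ & $X_0,Y_0,L_+,L_-$\\
$Y_0$ & $1$ & $E_0,E_Y,X_+,X_-$ & $E_1$ & $1$ & $X_+,Y_+,L_+$\\
$X_+$ & $2$ & $E_1,E_4,E_X,Y_0$ & $E_2$ & $1$ & $X_-,Y_+,L_-$\\
$X_-$ & $2$ & $E_2,E_3,E_X,Y_0$ & $E_3$ & $1$ & $X_-,Y_-,L_+$\\
$Y_+$ & $2$ & $E_1,E_2,E_Y,X_0$ & $E_4$ & $1$ & $X_+,Y_-,L_-$\\
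$Y_-$ & $2$ & $E_3,E_4,E_Y,X_0$ & $E_X$ & $1$ & $X_0,X_+,X_-$\\
$L_+$ & $2$ & $E_0,E_1,E_3$ & $E_Y$ & $1$ & $Y_0,Y_+,Y_-$\\
$L_-$ & $2$ & $E_0,E_2,E_4$ & & &
\end{tabular}
\caption{The faces of the second block.}\label{tab:faces}
\end{table}

The Euler number of $U_2=V_2\setminus D_2$ is $10-(2\cdot15-26)=6$. If $H$ is the pull-back of a line, then
\[
K_{V_2}+D_2\ \sim\ 5H-2E_0-(E_1+\dots+E_4+E_X+E_Y)\ \sim\ H+X_0+Y_0+L_++L_-+2E_0 .
\]
This class has square $15$. It is positive on the components of $D_2$ by \eqref{eq:area}, and on all other curves by the last expression. So it is ample.

Two chambers of the real arrangement will be important: the triangle $\Delta_X$ with vertices $(0,0)$, $(0,1)$, $(1,1)$, and the triangle $\Delta_Y$ with vertices $(0,0)$, $(1,0)$, $(1,1)$. In the block they become pentagons, whose edges lie successively on the faces
\begin{equation}\label{eq:pentagons}
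\Delta_X:\ L_+,\ E_0,\ X_0,\ Y_+,\ E_1;\qquad\quad \Delta_Y:\ L_+,\ E_0,\ Y_0,\ X_+,\ E_1 .
\end{equation}

\subsection{The gluings}\label{subsec:gluings}

We start from the disjoint union of the two blocks and perform, in order, the eleven gluings of Table \ref{tab:gluings}. An entry $(P,Q;n)$ means that the end $P$ of the first face is glued to the end $Q$ of the second with twist $n$. An asterisk denotes an end created by cutting.

\begin{table}[h]
\centering
\begin{tabular}{r|l|llll}
1 & $A_1\to B_2$ & $(B_1,A_1;1)$ & $(B_2,A_2;1)$ & $(B_3,A_3;-2)$ &\\
2 & $A_2\to B_1$ & $(B_2,A_1;1)$ & $(B_3,A_2;-1)$ & $(B_1,A_3;0)$ &\\
3 & $A_3\to L_+$ & $(B_1,E_1;1)$ & $(B_3,E_0;1)$ & $(B_2,E_3;0)$ &\\
4 & $B_3\to E_1$ & $(A_2,L_+;0)$ & $(A_3,X_+;1)$ & $(A_1,Y_+;0)$ &\\
5 & $E_4\to E_X$ & $(X_+,X_+;0)$ & $(L_-,X_-;1)$ & $(Y_-,X_0;1)$ &\\
6 & $E_0\to X_+^*$ & $(L_+,E_1;1)$ & $(Y_0,Y_0;0)$ & $(L_-,*;1)$ & $(X_0,*;1)$\\
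7 & $Y_0^*\to X_0$ & $(X_-,E_X;1)$ & $(E_Y,Y_-;2)$ & $(*,E_0;0)$ & $(*,Y_+;-1)$\\
8 & $X_-\to Y_-$ & $(E_2,E_3;0)$ & $(Y_0,E_4;1)$ & $(E_X,E_Y;1)$ & $(E_3,X_0;2)$\\
9 & $L_-\to E_Y$ & $(E_4,Y_-;1)$ & $(E_2,Y_+;1)$ & $(E_0,Y_0;1)$ &\\
10 & $E_3\to Y_+'$ & $(L_+,E_1;2)$ & $(X_-,X_0;0)$ & $(Y_-,*;0)$ &\\
11 & $E_2\to Y_+''$ & $(L_-,E_2;1)$ & $(Y_+,E_Y;1)$ & $(X_-,*;0)$ &
\end{tabular}
\caption{The gluings.}\label{tab:gluings}
\end{table}

We must define the faces $Y_+',Y_+'',X_+^*,Y_0^*$, and specify gluings 6 and 7 more closely. All remaining choices are arbitrary.

\begin{itemize}
\item[$\boldsymbol{(a)}$] Cut $Y_+$ along a curve which separates the ends $E_1,X_0$ from the ends $E_2,E_Y$ and bisects the area. Call the two halves $Y_+'$ and $Y_+''$, respectively. Changing the lift of the curve transfers weight from one half to the other; we choose it so that both have weight $1$.

\item[$\boldsymbol{(b)}$] After gluing 5, the quadrants at $X_+\cap E_4$ and $X_+\cap E_X$ form a straight corner. Weld it. The base of $X_+$ becomes a twice-punctured torus, in which the real ray $\{x=1,\ y\le-1\}$ closes up to a simple curve crossing the seam once. Cut along any lift of this curve. The resulting face $X_+^*$ has weight $2$, and its base is a four-punctured sphere.

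\item[$\boldsymbol{(c)}$] The edge of $\Delta_Y$ on $E_0$ joins the ends $L_+,Y_0$. Its edge on $X_+^*$ joins the ends $E_1,Y_0$. We choose gluing 6 so that, on the bases, it takes the first arc to the second up to isotopy.

\item[$\boldsymbol{(d)}$] After gluing 6, the quadrants at $Y_0\cap E_0$ and $Y_0\cap X_+$ form a straight corner. Weld it. Consider the loop which starts in $\Delta_Y$, leaves through the edge on $E_0$, crosses gluing 6, and comes back to $\Delta_Y$ along a fibre of $X_+^*$, as $\boldsymbol{(c)}$ allows. Sliding the crossing point along the edge to the end $Y_0$, we deform this loop into a loop $b$ in the face $Y_0$. It lifts a simple curve crossing the seam once. Cut along $b$. The resulting face $Y_0^*$ has weight $1$, and its base is a four-punctured sphere.

\item[$\boldsymbol{(e)}$] The seam of $\boldsymbol{(d)}$ is now an arc joining the two new ends of $Y_0^*$. We choose gluing 7 so that, on the bases, it takes this arc to the edge of $\Delta_X$ on $X_0$, up to isotopy. That edge joins the ends $E_0,Y_+$.
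\end{itemize}

The choices in $\boldsymbol{(c)}$ and $\boldsymbol{(e)}$ are possible because the pure mapping class group of a punctured sphere acts transitively on the isotopy classes of simple arcs joining two given punctures.

In each row of Table \ref{tab:gluings} the two bases are spheres with the same number $k$ of punctures, both have area $k-2$, and \eqref{eq:sum} holds. So Lemma \ref{lem:gluing} applies. Every face is used exactly once, and we end with a connected block without boundary.

\subsection{The corners}

To find the corners we follow Table \ref{tab:gluings} from one quadrant to the next. We write $PQ$ for the quadrant at $P\cap Q$, and $*$ for a straight corner created by cutting, which contributes a twist $0$. An arrow labelled $i$ crosses gluing $i$ from its first face to its second, and an arrow labelled $\overline{i}$ crosses it backwards. The last arrow returns to the first quadrant.
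\[
\begin{array}{lll}
C_1: & A_1B_1\go{1}A_1B_2\go{1}A_2B_2\go{2} & (1,1,1)\\
C_2: & L_+E_1\back{4}A_2B_3\go{2}A_2B_1\go{2}A_3B_1\go{3} & (0,-1,0,1)\\
C_3: & A_3B_3\go{3}L_+E_0\go{6}X_+E_1\back{4} & (1,1,1)\\
C_4: & A_1B_3\go{1}A_3B_2\go{3}L_+E_3\go{10}Y_+E_1\back{4}\qquad & (-2,0,2,0)\\
C_5: & X_-Y_0\go{7}X_0E_X\back{5}Y_-E_4\back{8} & (1,1,1)\\
C_6: & L_-E_4\go{5}X_-E_X\go{8}Y_-E_Y\back{9} & (1,1,1)\\
C_7: & L_-E_2\go{11}Y_+E_2\go{11}Y_+E_Y\back{9} & (1,1,1)\\
C_8: & X_-E_2\go{8}Y_-E_3\go{10}*\back{11} & (0,0,0,0)
\end{array}
\]
These eight corners are regular. They account for $25$ of the $9+26$ nodes, and the two weldings account for four more. The last six nodes lie on a single corner:
\[
C_9:\quad X_-E_3\go{8}Y_-X_0\back{7}Y_0E_Y\back{9}L_-E_0\go{6}*\back{6}X_0E_0\back{7}*\go{7}X_0Y_+\back{10}.
\]
Its twists are $(2,2,1,1,0,1,0,0,-1,0)$, and \eqref{eq:fan} gives for $v_2,\dots,v_{11}$ the vectors
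\[
(-1,-2),\ (2,3),\ (-1,-1),\ (-1,-2),\ (1,1),\ (0,1),\ (-1,-1),\ (0,-1),\ (1,0),\ (0,1).
\]
Thus $C_9$ has trivial monodromy. It is not regular, since these vectors turn three times around the origin.

Let $(M^\circ,\omega^\circ)$ be obtained by filling $C_1,\dots,C_8$. All identifications were made along circle bundles, and only tori were added or removed. Hence $e(M^\circ)=e(U_1)+e(U_2)$, and we have proved the following.

\begin{proposition}\label{prop:open}
The symplectic manifold $M^\circ$ is connected, has no boundary, and has Euler number $7$. Outside a compact set it is $T^2\times(D^2\setminus0)$, with a form of type \eqref{eq:end}.
\end{proposition}

\section{The open manifold $M^\circ$: fundamental group}\label{sec:group}

Put $G=\pi_1(M^\circ)$. We join the two blocks by a path crossing gluing 3 in the corner $C_2$. Then $G$ is generated by the images of $\pi_1(U_1)$ and $\pi_1(U_2)$, together with one loop $g_i$ crossing gluing $i$ for each $i$, where $g_3=1$. All groups below are regarded as subgroups of $G$. In particular, we write $N$ for the image of $\pi_1(U_1)$.

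\subsection{The image of the first block is nilpotent}

Take the base point in the product of the two upper half-planes. Using paths in this contractible set, we get meridians $x_i$ of $A_i$ and $y_j$ of $B_j$ which generate $N$ and satisfy
\[
x_1x_2x_3=y_1y_2y_3=1,\qquad [x_i,y_j]=1 .
\]
Gluings 1 and 2 respect the cyclic order of the three punctures. So, up to isotopy, they preserve the upper half-planes of the bases. Let $t=g_1$ and $s=g_2$ be loops crossing them over these half-planes. By \eqref{eq:loops},
\begin{equation}\label{eq:ts}
t^{-1}x_1t=y_2^{-1},\qquad t^{-1}y_1t=x_1y_2^{-1},\qquad t^{-1}y_2t=x_2y_2^{-1},\qquad s^{-1}y_1s=x_3 .
\end{equation}
Sliding the three crossing points to the appropriate ends, we deform $t\,t\,s$ into a loop in the corner $C_1$. This corner has been filled, so
\begin{equation}\label{eq:C1}
t^2s=x_1^{k}y_1^{l}\qquad\text{for some }k,l\in\ZZ .
\end{equation}

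\begin{proposition}\label{prop:nilpotent}
The group $N$ is nilpotent and is normalized by $t$. Let $\tau$ be the automorphism of $N/N'$ induced by $g\mapsto t^{-1}gt$. Then $x_1$ generates $N/N'$ as a $\ZZ[\tau^{\pm1}]$-module, and
\begin{equation}\label{eq:poly}
(\tau+1)(\tau^4-1)=\tau^3 .
\end{equation}
In particular $\tau^4-1$ is invertible.
\end{proposition}

\begin{proof}
Put $u_n=t^{-n}x_1t^n$ and $w_n=u_nu_{n+1}$. The first three relations in \eqref{eq:ts} give
\begin{equation}\label{eq:dictionary}
x_1=u_0,\qquad x_2=w_1^{-1},\qquad x_3=w_1u_0^{-1},\qquad y_1=w_{-1},\qquad y_2=u_1^{-1}.
\end{equation}
Since the $x_i$ commute with the $y_j$, for all $n$ we have
\[
[u_n,u_{n+1}]=[w_n,w_{n+2}]=1 .
\]
The last relation in \eqref{eq:ts}, together with \eqref{eq:C1}, gives
\begin{equation}\label{eq:recurrence}
w_{n-3}=u_n^{k}\,w_{n+1}\,u_n^{-k-1}.
\end{equation}
This relation involves only $u_{n-3},u_{n-2},u_n,u_{n+1},u_{n+2}$, and the first and the last of these occur once. So any five consecutive $u_n$ generate all the others. By \eqref{eq:dictionary}, $N$ is generated by $u_{-1},u_0,u_1,u_2$. To treat all the $u_n$ at once, \emph{we enlarge $N$ from now on to the group generated by all of them}; this is the group to which the statement refers, and it contains the image of $\pi_1(U_1)$. It is normalized by $t$, and abelianizing \eqref{eq:recurrence} gives \eqref{eq:poly}.

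It remains to prove nilpotency. If $z$ commutes with $g$ and $h$, then $\langle g,h\rangle'=\langle gz,h\rangle'$. Let $P_n=\langle u_n,w_{n+1}\rangle'$. Apply this remark twice with $z=u_{n+1}$, then with $z=w_{n+2}$, and finally use \eqref{eq:recurrence}. We obtain
\begin{equation}\label{eq:periodic}
P_n=\langle u_n,u_{n+2}\rangle'=\langle w_n,u_{n+2}\rangle'=\langle w_n,u_{n+3}\rangle'=\langle w_{n+4},u_{n+3}\rangle'=P_{n+3}.
\end{equation}
The elements $u_{n+1}$ and $w_{n-1}$ centralize $P_n$. Hence $P_0$ is centralized by $u_j$ for $j\equiv1$ and by $w_j$ for $j\equiv2\pmod 3$. By \eqref{eq:recurrence} with $n\equiv1$, it is also centralized by $w_j$ for $j\equiv1$. Since $u_{j+1}=u_j^{-1}w_j$, every $u_j$ centralizes $P_0$. Conjugating by $t$, we see that all the $P_n$ are central in $N$.

Modulo the subgroup generated by the $P_n$, equation \eqref{eq:periodic} shows that $u_i$ and $u_j$ commute for $|i-j|\le3$. Then \eqref{eq:recurrence} shows that $u_{n-2}$ commutes with $u_{n+2}$. So five consecutive generators commute, and the quotient is abelian. Thus $N$ is nilpotent.
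\end{proof}

In the rest of the paper, therefore,
\[
N=\langle\, t^{-n}x_1t^n\;:\;n\in\ZZ\,\rangle\ \supseteq\ \operatorname{im}\pi_1(U_1),\qquad s\in t^{-2}N .
\]

\subsection{The images of both blocks are trivial}

\begin{proposition}\label{prop:N}
The group $N$ is trivial.
\end{proposition}

\begin{proof}
Base the second block in the quadrant $L_+E_1$. This is a vertex of both pentagons in \eqref{eq:pentagons}.

\smallskip
\emph{Step 1: the faces $L_+$ and $E_1$.} Since $g_3=1$, the group of the face $L_+$ lies in $N$. Take for $g_4$ the loop crossing gluing 4 in the corner $C_2$. This corner is filled, so $g_4\in s^2N=t^{-4}N$. As $t$ normalizes $N$, the group of the face $E_1$ also lies in $N$.

\smallskip
\emph{Step 2: the loop $b$.} In \S\ref{subsec:gluings}$\boldsymbol{(d)}$, slide the crossing point to the end $L_+$ instead of the end $Y_0$. This shows that $b$, based through $\Delta_Y$, is homotopic to a loop which runs inside $L_+$ to the corner $C_3$, crosses gluing 6 there, and returns inside $E_1$. Since $C_3$ is filled, we can replace this crossing by a crossing of gluing 3 backwards followed by a crossing of gluing 4. Hence
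\begin{equation}\label{eq:b}
b\in t^{-4}N .
\end{equation}

\smallskip
\emph{Step 3: a nilpotent subgroup containing $b$.} Base the meridians of $E_0$, $X_0$ and $Y_+$ through $\Delta_X$. The first lies in the group of $L_+$ and the third in the group of $E_1$, so both lie in $N$. The second commutes with both. Therefore the three meridians generate a nilpotent group. This is the group of the part of the face $X_0$ lying over a neighbourhood of the edge of $\Delta_X$ and of the two ends which that edge joins.

Let $a$ be the meridian of $E_0$, based through $\Delta_Y$. It lies in $N$ by Step 1. In the welded face $Y_0$ it is a lift of the seam. So the loops around the two new ends of $Y_0^*$, connected along the seam, are $b$ and $a^{\pm1}ba^{\mp1}$, up to inversion. By \S\ref{subsec:gluings}$\boldsymbol{(e)}$, gluing 7 conjugates them into the nilpotent group just found. Hence $\langle b,\,aba^{-1}\rangle$ is nilpotent.

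This group contains $b$ and $[a,b]\in N$, so a sufficiently long commutator $[\dots[[a,b],b],\dots,b]$ is trivial. By \eqref{eq:b}, some power of $\tau^4-1$ annihilates the class of $a$ in $N/N'$. Since $\tau^4-1$ is invertible, $a\in N'$.

\smallskip
\emph{Step 4: conclusion.} The entry $(B_3,E_0;1)$ of gluing 3 shows that $a$ is conjugate in $N$ to $y_3x_3^{-1}$. By \eqref{eq:dictionary}, in $N/N'$ we have
\[
x_3=(\tau^2+\tau-1)\,x_1,\qquad y_3=(\tau-1-\tau^{-1})\,x_1,\qquad a=-\tau^{-1}(\tau^3+1)\,x_1 .
\]
So $\tau^3=-1$, and \eqref{eq:poly} becomes $(\tau+1)^2=1$, that is, $\tau=-2$. It follows that $N/N'$ is cyclic. Being nilpotent, $N$ is cyclic too, and therefore $a=1$.

The entry $(*,E_0;0)$ of gluing 7 makes $b^{\pm1}$ conjugate to a meridian of $E_0$. Hence $b=1$. By \eqref{eq:b} we get $t^4\in N$, so $\tau^4-1$ is zero. As it is also invertible, $N=1$.
\end{proof}

\begin{lemma}\label{lem:U2}
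The image of $\pi_1(U_2)$ in $G$ is trivial.
\end{lemma}

\begin{proof}
Let us say that a component of $D_2$ \emph{dies} if its meridian is trivial in $G$. The group $\pi_1(U_2)$ is normally generated by the meridians of the eight lines, so we must show that all eight die. Recall that the meridian of an exceptional curve is a product of meridians of the lines which meet it, one for each line.

The groups of the faces $L_+$ and $E_1$ lie in $N=1$. So $L_+$, $E_0$, $X_+$ and $Y_+$ die. The entry $(*,Y_+;-1)$ of gluing 7 makes $b^{\pm1}=1$ conjugate to the product of the meridians of $Y_+$ and $X_0$. So $X_0$ dies, and then $Y_0$ dies by gluing 7. The relation on $E_0$ shows that $L_-$ dies, and then $E_Y$ dies by gluing 9. The relation on $E_Y$ shows that $Y_-$ dies. Finally $X_-$ dies by gluing 8.
\end{proof}

\subsection{The remaining generators}

\begin{theorem}\label{thm:group}
The group $G$ is cyclic of order dividing $4$. In the end $T^2\times(D^2\setminus0)$, the factor $T^2$ has trivial image in $G$, and a loop $m$ around the puncture generates $G$.
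\end{theorem}

\begin{proof}
By Proposition \ref{prop:N} and Lemma \ref{lem:U2}, the factor $T^2$ has trivial image and $G$ is generated by the $g_i$.

The loop along which we cut in \S\ref{subsec:gluings}$\boldsymbol{(b)}$ crosses gluing 5 once and otherwise stays in the second block. So it represents $g_5^{\pm1}$. Gluing 6 identifies it with a loop in the face $E_0$, hence $g_5=1$. Likewise $g_6=b=1$.

Now the class of any loop is the product of the $g_i^{\pm1}$ over the gluings which it crosses. The corners $C_1,\dots,C_4$ give
\[
g_2=t^{-2},\qquad g_4=t^{-4},\qquad g_6=t^{-4},\qquad g_{10}=t^{-5},
\]
so $t^4=1$. The corners $C_5,C_6,C_7$ give $g_7=g_8=g_9=g_{11}^2$, and $C_8$ gives $g_8g_{10}=g_{11}$. Hence $g_{11}=g_{10}^{-1}=t^5$, and $t$ generates $G$. Reading along $C_9$, we find
\[
m=g_8\,g_7^{-1}g_9^{-1}g_{10}^{-1}=t^{-5}=t^{-1}.\qedhere
\]
\end{proof}

\section{The closed manifold $M$}\label{sec:closed}

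\subsection{The symplectic form}

Let $M$ be the closed oriented $4$-manifold obtained from $M^\circ$ by completing the end $T^2\times(D^2\setminus0)$ to $T^2\times D^2$, and put $T=T^2\times0$. By Proposition \ref{prop:open} and Theorem \ref{thm:group},
\[
e(M)=7,\qquad \pi_1(M)=1 .
\]
The next proof combines the perturbation used by Gompf in \cite[Lemma 1.6]{Go} with Thurston's construction of symplectic forms on fibrations \cite{Th}.

\begin{proposition}\label{prop:symplectic}
The manifold $M$ carries symplectic forms for which $T$ is a symplectic torus.
\end{proposition}

\begin{proof}
Let $M_c$ be the complement in $M$ of the interior of $T^2\times D^2$. By Theorem \ref{thm:group},
\[
H^3(M_c,\partial M_c;\RR)\cong H_1(M_c;\RR)=0 .
\]
So $H^2(M_c;\RR)\to H^2(\partial M_c;\RR)$ is onto. Hence the form $d\theta_1\wedge d\theta_2$ on $T^2\times D^2$ extends to a closed $2$-form $\eta$ on $M$.

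Choose a function $f$ on $D^2$ which vanishes near $0$ and equals $1$ outside a smaller closed disc $D'$. Let $\omega_0$ be the closed form on $M$ equal to $\omega^\circ$ on $M_c$, and to $d(fp_1\,d\theta_1+fp_2\,d\theta_2)$ on $T^2\times D^2$. Let $\beta$ be the pull-back of a $2$-form with compact support in the interior of $D^2$, chosen so that $\eta\wedge\beta\ge0$, with strict inequality over $D'$. Put
\begin{equation}\label{eq:omega}
\omega_\varepsilon=\omega_0+\varepsilon\eta+\kappa\beta .
\end{equation}
For all small $\varepsilon>0$ this form is non-degenerate on $M_c$, whatever $\kappa$ is. On $T^2\times D^2$ we have
\[
\omega_\varepsilon^2=\omega_0^2+2\varepsilon\kappa\,\eta\wedge\beta ,
\]
and $\omega_0^2>0$ outside $T^2\times D'$. So $\omega_\varepsilon$ is symplectic if $\kappa=\kappa(\varepsilon)$ is large enough. Its restriction to $T$ is $\varepsilon\,d\theta_1\wedge d\theta_2$.
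\end{proof}

\subsection{The homeomorphism type}

We shall use the following facts about the Seiberg--Witten basic classes of a closed $4$-manifold with $b^+>1$.
\begin{itemize}
\item[$\boldsymbol{(i)}$] If $\omega$ is a symplectic form with canonical class $K$, then $K$ is a basic class, and every basic class $K'$ satisfies $K'\cdot[\omega]\le K\cdot[\omega]$ \cite{T94,T95}.
\item[$\boldsymbol{(ii)}$] Every basic class vanishes on every embedded torus of square zero \cite{KM}.
\item[$\boldsymbol{(iii)}$] A connected sum of two manifolds with $b^+>0$ has no basic classes \cite{Wi}.
\end{itemize}

\begin{theorem}\label{thm:homeo}
We have $\sigma(M)=1$. The manifold $M$ is homeomorphic but not diffeomorphic to $3\CP\#2\CPb$.
\end{theorem}

\begin{proof}
We have $b_2(M)=5$, and $b^+$ is odd because $M$ is symplectic and simply connected. The class of $T$ is non-zero and has square zero. So the intersection form is indefinite, and $b^+$ is $1$ or $3$.

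If $b^+=1$, then $K^2=2e+3\sigma=5>0$, and the orthogonal complement of $K$ is negative definite. But it contains $[T]$, by the adjunction formula. This is a contradiction, so $b^+=3$ and $b^-=2$.

A unimodular form of signature $1$ is odd. Thus the intersection form is $3\langle1\rangle\oplus2\langle-1\rangle$, and Freedman's theorem \cite{Fr} gives the homeomorphism. There is no diffeomorphism, by $\boldsymbol{(i)}$ and $\boldsymbol{(iii)}$.
\end{proof}

\subsection{Minimality}

On the two log surfaces we chose the symplectic class to be the log canonical class. We now show that this equality survives the gluings, up to classes of tori. Let $K$ be the canonical class of $\omega_\varepsilon$, with $\varepsilon$ small.

\begin{lemma}\label{lem:canonical}
The class $[\omega_0]-K\in H^2(M;\RR)$ is Poincar\'e dual to a linear combination of embedded tori of square zero.
\end{lemma}

\begin{proof}
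Let $Z\subset M$ be the union of $T$, of the eight tori added by filling, and of the two tori added by welding. Each of the last two lost a circle when we cut, and that circle has been restored as a circle in $T$. These eleven tori generate $H_2(Z)$, and each can be pushed into a nearby quadrant, where it becomes a smooth torus of square zero. Since $H^2(M,M\setminus Z)\cong H_2(Z)$, it is enough to prove that $[\omega_0]-K$ vanishes on every $2$-cycle $\Sigma$ in $M\setminus Z$. On this open set $[\omega_0]$ restricts to $[\omega^\circ]$, and $K$ restricts to the canonical class of $\omega^\circ$.

Let $(V,D)$ be the disjoint union of our two log surfaces. Cut $\Sigma$ along the glued faces and project it to $V$. We get a $2$-chain whose boundary consists, for each gluing, of a $1$-cycle in the base of the first face and of minus its image in the base of the second.

For each gluing, take the part of the base over which the face avoids $Z$. Fill in those of its punctures which correspond to nodes of $D$ on both sides. The result is a sphere, except for gluings 6, 7, 10 and 11, where it is an open disc. So the $1$-cycle bounds a $2$-chain there. Capping off with these chains and with their images, we obtain a $2$-cycle $\overline\Sigma$ in $V$. The caps come in pairs with opposite signs, and the gluing maps preserve area. Hence
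\[
\omega^\circ(\Sigma)=\omega(\overline\Sigma).
\]

The same cancellation holds for the canonical class. Near a face, the tangent bundle of the block is the sum of the tangent bundle of the base and of the trivial bundle spanned by $\partial_\rho,\partial_\varphi$. The latter corresponds to the span of $z\partial_z$, where $z$ is a local equation of the component of $D$. So the canonical bundle of the block is, as a complex line bundle, the pull-back of $K_V+D$.

A gluing map acts by $-1$ on the trivial summand, and on the quotient by the differential of the map between the bases. Up to homotopy, it therefore acts on canonical bundles through an isomorphism between the restrictions of $K_V+D$ to the two bases, which are their logarithmic cotangent bundles. This isomorphism extends over the punctures that we filled in, because there the map is the identity in the coordinates $(x,\theta)$. Computing with connections which correspond under these isomorphisms, we find that the caps cancel again, so that
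\[
K(\Sigma)=(K_V+D)(\overline\Sigma).
\]
Since $[\omega]=c_1(K_V+D)$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:minimal}
The manifold $M$ is minimal.
\end{theorem}

\begin{proof}
Suppose that $E$ is the class of an embedded sphere of square $-1$. The number $K\cdot E$ is odd. The reflection in $E$ is induced by a diffeomorphism, so $K'=K+2(K\cdot E)E$ is a basic class. Applying $\boldsymbol{(ii)}$ to $K$ and $K'$, we see that $E$ is orthogonal to every embedded torus of square zero.

By Lemma \ref{lem:canonical}, $K\cdot E=[\omega_0]\cdot E$; in particular this number does not depend on $\varepsilon$. Moreover $[\beta]\cdot E=0$, since $[\beta]$ is dual to a multiple of $T$. So \eqref{eq:omega} gives
\[
[\omega_\varepsilon]\cdot E=K\cdot E+\varepsilon\,[\eta]\cdot E .
\]
For small $\varepsilon$ this has the sign of $K\cdot E$. Then $K'\cdot[\omega_\varepsilon]>K\cdot[\omega_\varepsilon]$, which contradicts $\boldsymbol{(i)}$.
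\end{proof}

\subsection{Infinitely many smooth structures}

\begin{corollary}\label{cor:infinite}
There are infinitely many pairwise non-diffeomorphic minimal symplectic $4$-manifolds homeomorphic to $3\CP\#2\CPb$. They are all irreducible.
\end{corollary}

\begin{proof}
Let $J\subset S^3$ be a fibred knot of genus $g\ge1$. Let $M_J$ be the result of knot surgery along $T$ \cite{FS98}. Thus we replace $T^2\times D^2$ by the product of $S^1$ and the exterior of $J$. The longitude of $J$ is glued to $m$, while the factor $S^1$ and the meridian of $J$ are glued to the generators of $T^2$.

By Theorem \ref{thm:group} these generators are trivial in $G$. So the knot group dies, and with it $m$ and all of $G$. Hence $M_J$ is simply connected. It has $e=7$ and $\sigma=1$, so it is homeomorphic to $M$. It is the symplectic sum, along tori, of $M$ and of the aspherical manifold $S^1\times S^3_0(J)$. Both are minimal and neither is ruled, so $M_J$ is minimal by Usher's theorem \cite{Us}. Simply connected minimal symplectic $4$-manifolds are irreducible \cite{HK}.

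Since $b^+>1$ and $T$ is homologically essential, the Seiberg--Witten series of $M_J$ is that of $M$ multiplied by the symmetrized Alexander polynomial $\Delta_J(\exp 2[T])$; see \cite{FS98}, and \cite{T01} for the gluing formula along an arbitrary essential torus. The series of $M$ is non-zero and $\Delta_J$ has span $2g$. So $M_J$ has two distinct basic classes whose difference is divisible by an integer at least $4g$. As $g$ grows, we obtain infinitely many diffeomorphism types.
\end{proof}

\subsection{Concluding remarks}

\begin{remark}
The signature was found indirectly in Theorem \ref{thm:homeo}. The outcome agrees with the additivity of the logarithmic Chern numbers of the two pieces: $c_1^2(M)=2+15$, just as $e(M)=1+6$.
\end{remark}

\begin{remark}
Welding a seam and then cutting along a transverse curve plays the role that Luttinger surgery \cite{ADK} has in the constructions of \cite{BK,FPS}. It changes the fundamental group and leaves the characteristic numbers alone. The two steps of this kind supply the relations $g_5=g_6=1$. These make $H_1(M^\circ)$ finite, which is what allows us to close up the corner $C_9$ symplectically.
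\end{remark}

\begin{remark}
We do not know whether $M$ is diffeomorphic to a complex surface. Nor do we know which points with $\chi\ge3$ on the line $c_1^2=9\chi-1$ are realized by simply connected symplectic $4$-manifolds.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{ABBKP} A. Akhmedov, S. Baldridge, R. \.I. Baykur, P. Kirk, B. D. Park, \emph{Simply connected minimal symplectic 4-manifolds with signature less than $-1$}, J. Eur. Math. Soc. 12 (2010).

\bibitem{AP} A. Akhmedov, B. D. Park, \emph{Exotic smooth structures on small 4-manifolds with odd signatures}, Invent. Math. 181 (2010).

\bibitem{APSY} A. Akhmedov, B. D. Park, S. Sakall{\i}, S.-K. Yeung, \emph{Finite cyclic fundamental groups and exotic universal covers from the Cartwright--Steger surface}, arXiv:2610.23711.

\bibitem{ASY} A. Akhmedov, S. Sakall{\i}, S.-K. Yeung, \emph{Complex ball quotients and new symplectic 4-manifolds with nonnegative signatures}, Taiwanese J. Math. 28 (2024).

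\bibitem{AY} A. Akhmedov, S.-K. Yeung, \emph{Torus surgery constraints and intermediate covers of the Cartwright--Steger surface}, arXiv:2610.06442.

\bibitem{ADK} D. Auroux, S. K. Donaldson, L. Katzarkov, \emph{Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. 326 (2003).

\bibitem{BK} S. Baldridge, P. Kirk, \emph{A symplectic manifold homeomorphic but not diffeomorphic to $\CP\#3\CPb$}, Geom. Topol. 12 (2008).

\bibitem{Ba} R. \.I. Baykur, \emph{Small exotic 4-manifolds with signature zero}, arXiv:2611.39081.

\bibitem{BH} R. \.I. Baykur, N. Hamada, \emph{Exotic 4-manifolds with signature zero}, arXiv:2305.10908.

\bibitem{FPS} R. Fintushel, B. D. Park, R. J. Stern, \emph{Reverse engineering small 4-manifolds}, Algebr. Geom. Topol. 7 (2007).

\bibitem{FS98} R. Fintushel, R. J. Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. 134 (1998).

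\bibitem{FS11} R. Fintushel, R. J. Stern, \emph{Pinwheels and nullhomologous surgery on 4-manifolds with $b^+=1$}, Algebr. Geom. Topol. 11 (2011).

\bibitem{FPR} M. Franciosi, R. Pardini, S. Rollenske, \emph{Computing invariants of semi-log-canonical surfaces}, Math. Z. 280 (2015).

\bibitem{Fr} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem{Go} R. E. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).

\bibitem{Got} M. J. Gotay, \emph{On coisotropic imbeddings of presymplectic manifolds}, Proc. Amer. Math. Soc. 84 (1982).

\bibitem{HK} M. J. D. Hamilton, D. Kotschick, \emph{Minimality and irreducibility of symplectic four-manifolds}, Int. Math. Res. Not. (2006), Art. ID 35032.

\bibitem{KM} P. B. Kronheimer, T. S. Mrowka, \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. 1 (1994).

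\bibitem{MS} D. McDuff, M. Symington, \emph{Associativity properties of the symplectic sum}, Math. Res. Lett. 3 (1996).

\bibitem{Su} A. I. Suciu, \emph{Translated tori in the characteristic varieties of complex hyperplane arrangements}, Topology Appl. 118 (2002).

\bibitem{Sy} M. Symington, \emph{A new symplectic surgery: the 3-fold sum}, Topology Appl. 88 (1998).

\bibitem{T94} C. H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994).

\bibitem{T95} C. H. Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995).

\bibitem{T01} C. H. Taubes, \emph{The Seiberg--Witten invariants and 4-manifolds with essential tori}, Geom. Topol. 5 (2001).

\bibitem{Th} W. P. Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. 55 (1976).

\bibitem{Us} M. Usher, \emph{Minimality and symplectic sums}, Int. Math. Res. Not. (2006), Art. ID 49857.

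\bibitem{Wi} E. Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett. 1 (1994).

\bibitem{Pen} \emph{Exotic symplectic $S^2\times S^2$ and $\CP\#\CPb$ via pencils}, arXiv:2612.33972.

\bibitem{Bra} \emph{Braided tori and small simply connected four-manifolds}, arXiv:2612.21066.

\end{thebibliography}

\end{document}
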